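# A Madsen–Weiss theorem for 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the stable integral homology of the diffeomorphism group and the mapping class group of every compact connected oriented 3-manifold, relative to a nonempty part of its boundary. The stabilisation is by connected sum with any manifold that has an $S^1\times S^2$ summand. We also identify the group completion of the monoid of all closed oriented 3-manifolds. The method is the splitting argument for operads with homological stability, applied to a resolution by surgeries.

## 1. Introduction

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. Write $Q=\Omega^\infty\Sigma^\infty$, with base component $Q_0$, and put $U_g=(S^1\times S^2)^{\# g}$.

Fix a connected 3-manifold $N$ and a nonempty compact subsurface $R\subset\partial N$. A closed manifold is treated by removing a ball and fixing the new boundary. Let $\mathrm{Diff}_R$ denote diffeomorphisms fixing $R$ pointwise, and let $\Gamma_R=\pi_0\mathrm{Diff}_R$.

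### Previous results

The stable homology of diffeomorphism groups is known for surfaces [MW] and in higher even dimensions [GRW]. Ebert [E] showed that the analogous formula fails in dimension three. The best results known there are the following.

* Hatcher and Wahl [HW10] proved that $H_i(\Gamma_R(N\# V^{\# n}))$ is independent of $n$ for $n\ge 2i+2$, when $R$ contains a boundary component. The recent survey [B+] records the calculation of the stable homology as open.
* Galatius [G] computed the stable homology of $\mathrm{Aut}(F_g)$, the quotient of $\Gamma_\partial(D^3\# U_g)$ by sphere twists.
* Hatcher announced in lectures that the stable homology of $B\mathrm{Diff}_\partial(D^3\# U_g)$ is that of $Q_0(BSO(4)_+)$. I know of no published proof. Barkan and Steinebrunner have announced a description of 3-manifold moduli spaces by modular operads; see [BBS2].
* Boyd, Bregman and Steinebrunner [BBS2] constructed a map from $B\mathrm{Diff}(M)$ to the moduli space of the irreducible factors of $M$. They described its fibre as a homotopy colimit and computed $H^*(B\mathrm{Diff}(U_2);\mathbb Q)$.

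### New results

Write $N=P_1\#\cdots\# P_k\# U_h$, with each $P_i$ irreducible and not $S^3$. Each boundary sphere contributes a factor $D^3$. Put $\mathsf P(N)=P_1\sqcup\dots\sqcup P_k$, and extend $\mathsf P$ to disconnected manifolds by disjoint union.

For a group $H$ of diffeomorphisms of a 3-manifold $M$, let $\mathfrak n\subset\pi_1H=\pi_2BH$ consist of the loops along which every frame traces a null-homotopic loop in the oriented frame bundle $\mathrm{Fr}(M)$. Let $BH^\flat$ be the 2-type obtained by killing $\mathfrak n$ and all $\pi_i$ with $i\geq3$. For example, $BSO(4)^\flat=K(\mathbb Z/2,2)$, for the action on $S^3$.

**Theorem A.** *There are integral homology equivalences*
$$\operatorname{hocolim}_g B\mathrm{Diff}_R(N\# U_g)\longrightarrow Q_0(BSO(4)_+)\times B\mathrm{Diff}_R(\mathsf P(N)),$$
$$\operatorname{hocolim}_g B\Gamma_R(N\# U_g)\longrightarrow Q_0(K(\mathbb Z/2,2)_+)\times B\mathrm{Diff}_R(\mathsf P(N))^\flat .$$

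**Theorem B.** *Let $V$ be a connected 3-manifold with an $S^1\times S^2$ summand. Let $V_1,\dots,V_m$ be the distinct diffeomorphism types of components of $\mathsf P(V)$. Let $\mathsf P'$ be the union of the components of $\mathsf P(N)$ that meet $R$ or are not among the $V_j$. There is an integral homology equivalence*
$$\operatorname{hocolim}_n B\mathrm{Diff}_R(N\# V^{\# n})\longrightarrow Q_0(BSO(4)_+)\times\prod_{j}Q_0(B\mathrm{Diff}(V_j)_+)\times B\mathrm{Diff}_R(\mathsf P').$$

**Theorem C.** *Let $\mathcal A=\coprod_M B\mathrm{Diff}_\partial(D^3\# M)$ be the monoid of all closed connected 3-manifolds under connected sum. Then*
$$\Omega_0B\mathcal A\simeq Q_0\Big(\big(\textstyle\coprod_P B\mathrm{Diff}(P)\big)_+\Big),$$
*where $P$ runs over the closed irreducible 3-manifolds, including $S^3$.*

*Theorems B and C also hold for mapping class groups, with $\flat$ applied to each classifying space on the right.*

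Hatcher's announcement is the first statement of Theorem A for $N=D^3$. Theorem B solves the stable homology problem for all Hatcher–Wahl connected-sum families whose stabilising manifold has an $S^1\times S^2$ summand.

We do not treat the remaining families, whose answer contains unstable information. For example, suppose $V$ is closed with no such summand and $N=D^3\# U_g$. Killing the copies of $\pi_1V$ shows that the stable rational homology of the mapping class groups contains $H_*(\mathrm{Aut}(F_g);\mathbb Q)$ for that fixed $g$.

### Method

The key idea comes from Basterra, Bobkova, Ponto, Tillmann and Yeakel [BBPTY, §§5–6]. If capping the inputs of an operad is a stable homology equivalence, then each free algebra splits stably into the operations without inputs and a free $E_\infty$-algebra. Applying this in each degree of a resolution gives a fibration with the operations without inputs as fibre.

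We apply this to a resolution whose inputs come in pairs and record surgeries, in the spirit of [MW]. Prime decomposition determines its total space (§§3–4). The required capping theorem is deduced from that calculation (§5), and the splitting argument then identifies the fibre (§6). Section 7 treats mapping class groups.

## 2. Preliminaries

All fibres, quotients and colimits of spaces are homotopical. The *moduli space* of a class of structured manifolds is the classifying space of its topological groupoid. We identify fibres of forgetful maps by isotopy extension.

We use Hatcher's theorem $\mathrm{Diff}_\partial(D^3)\simeq *$ [H83]. It gives $\mathrm{Diff}(S^3)\simeq SO(4)$. It also shows that balls with a given boundary, containing $j$ concentric spheres, have contractible moduli space. A sphere is *essential* if it bounds no ball.

We call the $p$-simplices of $\Delta^1$ *colours* and number them $0,\dots,p+1$, so that $d_i$ merges $i$ and $i+1$. The *end* colours are $0$ and the *top* colour $p+1$. The others are *inner*.

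**Lemma 2.1.** *Let $(E,\partial E)\to(F,F')$ be a map of pairs of simplicial spaces, with each subspace a union of components in each degree. Suppose it restricts to equivalences $E_p\setminus\partial E_p\to F_p\setminus F'_p$. If $|\partial E|\to|E|$ is an equivalence, so is $|F'|\to|F|$.*

*Proof.* The square is a pushout in each degree, hence after realisation. ∎

We always check the last hypothesis on the fibres of a map from $E$ to a constant simplicial space.

Let $Z$ be a space with an open, symmetric, irreflexive relation called *disjointness*. Let $C(Z)_p$ be the space of finite pairwise disjoint subsets coloured by $1,\dots,p+1$. Simplicial operators delete any element whose colour becomes $0$. Let $K(Z)\subset C(Z)$ be the part where the top colour occurs.

A point of $|C(Z)|$ is a configuration with weights in $[0,1]$, so $|C(Z)|$ is the cone on $|K(Z)|$. Rescaling weights identifies $|K(Z)|$ with the space of convex combinations of pairwise disjoint elements. Let $K^\delta$ be the corresponding simplicial complex on the discrete set $Z$. The next lemma is a form of the discretisation argument of [GRW].

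**Lemma 2.2.** *If $K^\delta$ and the links of all its simplices are contractible, then $|K(Z)|$ is contractible. This holds in particular if every finite subset of $Z$ is disjoint from a further element.*

*Proof.* For a simplex $B$ of $K^\delta$, let $Z^B$ be the open set of elements disjoint from $B$. For $n\ge1$, the open sets $\mathrm{Conf}_n(Z^B)$ cover the space $\mathrm{Conf}_n(Z)$ of disjoint $n$-tuples. The indices whose open sets contain a given tuple form the face poset of its link, which is contractible. By [Lu, Theorem A.3.1], $\mathrm{Conf}_n(Z)$ is therefore the homotopy colimit of this cover. Hence
$$\operatorname{hocolim}_B|K(Z^B)|\longrightarrow|K(Z)|$$
is an equivalence. Linear interpolation towards the coordinate in $K^\delta$ homotopes this map to one factoring through $K^\delta$, so it is also null-homotopic.

Under the last hypothesis, every finite subcomplex of $K^\delta$ or of a link lies in a cone there. ∎

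**Lemma 2.3.** *Let $W'$ be obtained from a 3-manifold $W$ by capping some, possibly none, of its boundary spheres. Let $Z$ be the space of spheres in $\operatorname{int}W$ that are essential in $W'$. If $Z\neq\emptyset$, then $|K(Z)|$ is contractible.*

*Proof.* This is the usual surgery argument; compare [H95, BBS1]. A finite subcomplex of the link of a simplex is coned off by a close parallel copy of a sphere in that simplex.

Given finitely many vertices of $K^\delta$, choose $S_0\in Z$ transverse to all of them. Among the discs in $S_0$ bounded by their intersection circles, choose one, $D$, of least area. Say $\partial D$ lies on the vertex $S$. Every given vertex disjoint from $S$ misses $D$.

Surgery on $S$ along $D$ gives two spheres, at least one of which, $S'$, is essential in $W'$. We can take $S'$ disjoint from $S$ and from all given vertices disjoint from $S$. Replacing $S$ by $S'$ is then a homotopy, and it reduces the total number of intersection circles. Eventually $S_0$ is a cone point. Apply Lemma 2.2. ∎

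## 3. The surgery resolution

We may assume that $N$ has no $S^1\times S^2$ summand.

A *neck* in $M$ is an orientation-preserving embedding $S^2\times[-1,1]\to\operatorname{int}M$, taken modulo the action $A(x,t)=(Ax,\det(A)t)$ of $O(3)$. The space of necks is equivalent to the space of their central spheres.

A neck can be *erased*, meaning forgotten. It can also be *cut*: cut along its central sphere and cap both sides. Cutting leaves a *pair* of balls, parametrised up to a simultaneous action of $O(3)$, from which $M$ is recovered by $0$-surgery.

Let $X_p=X_p(N)$ be the moduli space of the following data:

* a possibly disconnected $M$ with $R\subset\partial M$, such that $\mathsf P(M)$ is diffeomorphic to $\mathsf P(N)$ relative to $R$;
* finitely many disjoint necks in $M$, with inner colours.

A simplicial operator acts on the colours, erases the necks that acquire colour $0$, and cuts those that acquire the top colour. Uniqueness of prime decomposition shows that this defines a simplicial space. We use four related simplicial spaces.

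* $X^c\subset X$ is the part where the complement of the necks is connected. Thus $X^c_0=\coprod_gB\mathrm{Diff}_R(N\# U_g)$.
* $\mathcal S$ is defined like $X$, but with $M$ a possibly empty union of 3-spheres. It is an $E_\infty$-monoid acting on $X$ by disjoint union.
* $\bar X$ is obtained from $X$ by discarding all $S^3$ components, including those created by cuts. Since $X_p\simeq\mathcal S_p\times\bar X_p$, it is the quotient of $X$ by $\mathcal S$.
* $\mathcal L$ records only the coloured necks. Thus $\mathcal L_p$ is the free $E_\infty$-monoid on $BO(3)\times\{1,\dots,p\}$. The forgetful maps from $X$ and $\mathcal S$ to $\mathcal L$ respect disjoint union.

Fix a disc in $R$. We equip our manifolds with a collar of this disc, the *root*, which diffeomorphisms fix and necks avoid. This is a contractible choice. Connected sum inside the root, followed by shrinking the root, gives simplicial maps over $\mathcal L$. Write $\sigma$ for connected sum with $S^1\times S^2$.

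Giving one additional neck a variable colour defines a simplicial homotopy from erasing it to cutting it. Using a small trivial neck, a connected-sum neck, or a nonseparating neck in the new handle, we obtain
$$\mathrm{id}\simeq(-\sqcup S^3),\qquad(-\# P)\simeq(-\sqcup P),\qquad\sigma\simeq\mathrm{id}.\tag{1}$$
The third homotopy preserves $X^c$. All three cover the same self-homotopy of $\mathrm{id}_{\mathcal L}$.

**Proposition 3.1.** *The inclusion $|X^c|\to|X|$ is an equivalence.*

*Proof.* Describe a simplex by its fully cut manifold $M'$ and its coloured pairs of balls. Call a pair *internal* if both balls lie in one component, and *connecting* otherwise. Filter $X$ lexicographically by $(n,m)$, where $n=|\pi_0M'|$ and $m$ is the number of internal pairs. Simplicial operators do not increase $(n,m)$, and $X^c$ is the part with $n=1$.

Fix $n\ge2$ and $m$. Let $E_p$ parametrise such manifolds $M'$ with $m$ internal pairs of arbitrary colours, and any number of connecting pairs coloured by $0,\dots,p$. Connecting pairs are deleted when they reach the top colour. Let $\partial E$ be the part where an end colour occurs.

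Map $E$ to $X$ by doing $0$-surgery on pairs of colour $0$ and deleting pairs of top colour. This identifies $E\setminus\partial E$ with the stratum $(n,m)$ and sends $\partial E$ to lower filtration.

Over the moduli space of $M'$ with its uncoloured internal pairs, the fibre of $(E,\partial E)$ is the product of pairs
$$(\Delta^1,\partial\Delta^1)^m\times(C(Z),K(Z)),$$
with the two end colours interchanged in the last factor. Here $Z$ is the space of connecting pairs, in which we may replace balls by framed points. Any finite set of these is disjoint from a further one. Apply Lemmas 2.2 and 2.1. ∎

## 4. The total space

Put $B(N)=B\mathrm{Diff}_R(\mathsf P(N))$. It is a constant simplicial subspace of both $X$ and $\bar X$, consisting of objects without necks.

Let $Y_p$ be the set of possibly empty words in the inner colours. A simplicial operator deletes letters that acquire colour $0$, and truncates the word just before the first letter that acquires the top colour. Prepending a letter of variable colour is a simplicial homotopy from the identity to the constant map at the empty word. Thus
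$$|Y|\simeq *.\tag{2}$$

**Proposition 4.1.** *The inclusion $B(N)\to|\bar X|$ is an equivalence.*

*Proof.* For a component with $k$ irreducible factors and $g$ summands $S^1\times S^2$, take the number $k+2g-1$. Let $\kappa(M)$ be the sum over components. Cutting an essential neck lowers $\kappa$, while cutting an inessential neck or erasing a neck preserves it. Also, $\kappa=0$ exactly when all components are irreducible.

An inessential neck bounds a unique ball. Call this ball a *leaf* if it contains no other neck. Call a neck *peripheral* if it bounds a ball containing exactly one leaf. The peripheral necks around a leaf are concentric. Read from the outside inwards, their colours form a nonempty word. Let $\ell$ be the number of leaves and $r$ the number of non-peripheral necks, except that we set $r=0$ when $\ell=0$.

Suppose a simplicial operator cuts no essential neck. Each new leaf comes from an old ball bounded by a surviving neck. These old balls have disjoint interiors, and each contains an old leaf. Consequently:

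> (∗) The number $\ell$ cannot increase. It is preserved exactly when every old leaf retains a peripheral neck. In that case no non-peripheral neck has been cut, and every surviving neck remains peripheral or non-peripheral as before.

We can therefore filter $\bar X$ lexicographically by $(\kappa,\ell,r)$. The first stratum is $B(N)$. We apply Lemma 2.1 to each later stratum.

*Case $\ell=0$, $\kappa>0$.* Let $E_p$ parametrise manifolds $M$ of complexity $\kappa$ with essential necks coloured by $1,\dots,p+1$. Let $\partial E$ be the part where the top colour occurs. Map to $\bar X$ by cutting the necks of top colour. Over the moduli space of $M$, the fibre is $(C(Z),K(Z))$, where $Z$ is the nonempty space of essential spheres. Lemma 2.3 applies.

*Case $\ell\geq1$.* Add to each leaf an uncoloured auxiliary neck, parallel to and just outside its outermost peripheral neck. This is a contractible choice. Let $\mathcal B$ be the moduli space of the resulting complements of the $\ell$ auxiliary balls, with their $r$ necks uncoloured.

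Let $E_p$ parametrise a point of $\mathcal B$, arbitrary colours on its $r$ necks, and a filling of each auxiliary sphere by a ball containing a possibly empty concentric family of necks with inner colours. Inside these balls, simplicial operators erase, cut and discard as in $\bar X$. Let $\partial E$ be the part where some family is empty or one of the $r$ necks has an end colour.

Map $E$ to $\bar X$ by forgetting the auxiliary necks and erasing or cutting the necks with end colours. This identifies $E\setminus\partial E$ with our stratum up to equivalence. By (∗), it sends $\partial E$ to lower filtration. By Hatcher's theorem, the fibre of $(E,\partial E)$ over $\mathcal B$ is
$$(\Delta^1,\partial\Delta^1)^r\times(Y,\{\emptyset\})^\ell .$$
The inclusion in this pair is an equivalence by (2). ∎

Each $\mathcal S_p$ is the free $E_\infty$-monoid on its connected objects. By the Barratt–Priddy–Quillen–Segal theorem [S], the group completion of $|\mathcal S|$ is $G=\Omega^\infty\mathbf s$, where
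$$\mathbf s=\big|[p]\mapsto\Sigma^\infty_+\mathcal S_p^{\mathrm{conn}}\big|.$$
Here a face of a connected object is the sum of its components. Similarly, the connected space $|\mathcal L|$ is $\Omega^\infty\mathbf l$, where $\mathbf l=\Sigma^\infty(BO(3)_+\wedge S^1)$.

**Proposition 4.2.** *There is a cofibre sequence $\Sigma^\infty_+BSO(4)\to\mathbf s\to\mathbf l$, whose first map includes the sphere without necks.*

*Proof.* Filter $\mathbf s$ by the number $\ell$ of leaves, now counting balls on either side of a neck. The argument for (∗) applies to each component of a face. The part with $\ell=0$ is $\mathbf s^0=\Sigma^\infty_+BSO(4)$, and $\ell=1$ does not occur.

If $\ell\ge3$, a peripheral neck bounds a unique ball with one leaf, and at most one component of a face still has $\ell$ leaves. Refine the filtration by $r$. The graded pieces are then $\Sigma^\infty|E/\partial E|$, with $E$ constructed as in the last case above. They vanish by (2).

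It remains to show that $\mathbf s^{\le2}/\mathbf s^0\to\mathbf l$ is an equivalence. An object with two leaves is a 3-sphere with a nonempty family of parallel necks. Let $O(3)$ act on $S^3\subset\mathbb R^3\oplus\mathbb R$ by $(A,\det A)$, and represent words by coloured latitudes. Hatcher's theorem identifies the moduli space of these objects with $(Y_p\setminus\{\emptyset\})_{hO(3)}$, where elements of determinant $-1$ reverse words.

Cutting latitudes gives models of the same kind, equivariantly and canonically up to the contractible choice of height coordinates. Our map is therefore the $O(3)$-homotopy orbits of a map of simplicial spectra that are sums of sphere spectra in each degree. On homology, that map is
$$\epsilon\colon A_\bullet\to D_\bullet .$$
Here $A_p$ is free abelian on nonempty words, $D_\bullet=\mathbb Z[\Delta^1]/\mathbb Z[\partial\Delta^1]$, and $\epsilon$ sends a word to the sum of its letters. A simplicial operator acts on $A$ by deleting letters of colour $0$, splitting at letters of top colour, and summing the nonempty pieces.

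The map
$$A_\bullet\to D_\bullet\otimes\mathbb Z[Y_\bullet],\qquad c_1\cdots c_j\mapsto\sum_{i=1}^j c_i\otimes(c_{i+1}\cdots c_j)$$
is simplicial. It is an isomorphism, being unitriangular with respect to length. Composing with $Y\to *$ gives $\epsilon$, which is thus an equivalence by (2). ∎

**Corollary 4.3.** *There is a $G$-equivariant equivalence $G\times B(N)\to|X|$. It induces an equivalence*
$$\operatorname{hofib}(|X^c|\to|\mathcal L|)\simeq Q(BSO(4)_+)\times B(N).$$

*Proof.* By the first homotopy in (1), $|\mathcal S|$ acts on $|X|$ by equivalences. The action therefore extends to $G$, with the same quotient $|\bar X|$. Proposition 4.1 says that $B(N)\to|X|$ is a section of this principal $G$-fibration, so it trivialises it. Since $B(N)$ maps to the base point of $|\mathcal L|$, Propositions 3.1 and 4.2 identify the fibre. ∎

## 5. Stability under capping

For a finite set $I$, let $N_I$ be $N$ with balls indexed by $I$ removed, and add the new boundary spheres to $R$. Put $\mathcal M(I)=X^c_0(N_I)$. A subscript $\infty$ denotes the telescope under $\sigma$.

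**Proposition 5.1.** *Capping gives a homology equivalence $\mathcal M(I)_\infty\to\mathcal M(\emptyset)_\infty$.*

For $N=D^3$, this is the stability condition in the definition of an operad with homological stability.

*Proof.* It suffices to use coefficients in an arbitrary field. Put $H_q(I)=H_q(\mathcal M(I)_\infty)$. Capping the sphere $i$ gives a map $c_i$, with a section $s_i$ that removes a ball in the root. On homology, operators with different indices commute. The commuting idempotents $s_ic_i$ give
$$H_q(I)\cong\bigoplus_{J\subset I}\widetilde H_q(J),\qquad\widetilde H_q(J)=\bigcap_{j\in J}\ker c_j\subset H_q(J).\tag{3}$$
Moreover, $\widetilde H_*(J)$ is the homology of the total fibre of the cube of chain complexes $I\mapsto C_*(\mathcal M(I)_\infty)$, for $I\subset J$. We must show that it vanishes when $J\ne\emptyset$.

We first show that
$$\widetilde H_q(J)=0\quad\text{for }|J|>2q.\tag{4}$$
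Since oriented 3-manifolds are parallelisable, the fibre of $\mathcal M(I)\to\mathcal M(\emptyset)$ over $M$ is $\mathrm{Conf}_I(\operatorname{int}M)\times SO(3)^I$. By [CEF, Theorem 6.4.3], the degree $a$ homology of the first factor is spanned by classes obtained from at most $2a$ points by adding stationary points near the boundary. By the Künneth theorem, the degree $q$ homology of the product is spanned in the same way from at most $2q$ points.

Thus the total fibre of the $J$-cube of chains on these fibres has no homology in degrees below $|J|/2$. Total fibres of chain complexes commute with colimits. Taking the colimit over the base, and then the telescope, proves (4).

Suppose the proposition fails. Choose the least $d$ such that $\widetilde H_d(J)\ne0$ for some nonempty $J$. By (4), we may choose such a $J$ of maximal size. Let $T_p$ be the total fibre of
$$I\longmapsto C_*\big(X^c_p(N_I)_\infty\big),\qquad I\subset J.$$

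The realisation $|T|$ is acyclic. Indeed, the capping maps between the spaces $|X(N_I)|$ are $G$-equivariant. On the quotients $B(N_I)$ they discard factors $B\mathrm{Diff}_\partial(D^3)\simeq *$, so they are equivalences. Proposition 3.1 transfers this to $X^c$.

On the other hand, the fibre of $X^c_p(N_I)\to\mathcal L_p$ over $t$ necks is $\mathcal M(I\sqcup\mathbf{2t})$, where $\mathbf{2t}$ is a set of size $2t$. So $T_p$ is a colimit over $\mathcal L_p$ of complexes with homology
$$\bigoplus_{J'\subset\mathbf{2t}}\widetilde H_*(J\sqcup J').$$
By our choices, this vanishes below degree $d$, and in degree $d$ only $J'=\emptyset$ contributes. Hence
$$0=H_d|T|=\operatorname{coker}(d_0-d_1\colon H_dT_1\to H_dT_0),$$
and $H_dT_1$ is spanned by classes obtained from $\widetilde H_d(J)$ by adding $t$ pairs of balls in the root. On these classes $d_0=\sigma^t$ and $d_1=1$. It follows that $\widetilde H_d(J)/(\sigma-1)=0$.

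But $\widetilde H_d(J)$ is $\mathbb Z$-graded by the number of $S^1\times S^2$ summands, and $\sigma$ is an isomorphism of degree one. This quotient is therefore isomorphic to each graded piece. So $\widetilde H_d(J)=0$, a contradiction. ∎

## 6. The theorems for diffeomorphism groups

**Proof of Theorem A.** Recording the necks and cutting them gives a map
$$(X^c_p)_\infty\longrightarrow\mathcal L_p\times\mathcal M(\emptyset)_\infty .$$
On the fibres over $\mathcal L_p$ it is a homology equivalence, by Proposition 5.1. This is our version of the splitting of [BBPTY].

Simplicial operators act on these fibres by capping spheres and by gluing pairs of spheres. Capping is a homology equivalence, so its section is one too. Gluing a pair, precomposed with this section, is $\sigma$. Hence gluing is also a homology equivalence.

If all simplicial operators induce homology equivalences between the fibres of a simplicial map, then a fibre in degree zero maps by a homology equivalence to the fibre of the realisation [MS, Proposition 4]. By the third homotopy in (1), $|X^c|\to|X^c_\infty|$ is an equivalence. Corollary 4.3 therefore gives a homology equivalence
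$$\chi\colon\mathcal M(\emptyset)_\infty\longrightarrow Q(BSO(4)_+)\times B(N).$$
Restrict to one component. ∎

**Proof of Theorems B and C.** The homotopies in (1) cover the same homotopy of $\mathcal L$. Following the reverse of the first by either of the others therefore gives a homotopy between maps into the fibre. For an irreducible $P\neq S^3$, we obtain
$$\chi(x\# P)+[S^3]\simeq\chi(x)\sqcup P,\qquad\chi(\sigma x)+[S^3]\simeq\chi(x).$$
Here $[S^3]$ translates the first factor, and $\sqcup P$ acts on the second.

After translating into $Q_0$, we can thus take the telescope of the maps $\chi$ along any sequence of connected sums. Connected sums commute on homology. So if $\sigma$ occurs infinitely often, Theorem A shows that the resulting map is a homology equivalence. The Barratt–Priddy–Quillen–Segal homology equivalences
$$\operatorname{hocolim}_nB\mathrm{Diff}(\sqcup_nP)\to Q_0(B\mathrm{Diff}(P)_+)$$
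now give Theorem B.

For Theorem C, use a sequence in which each of the countably many closed primes occurs infinitely often. The monoid $\mathcal A$ is homotopy commutative, so $\Omega_0B\mathcal A$ is the plus construction of this telescope [RW]. Our map factors through the plus construction, because its target has abelian fundamental group. The result is a homology equivalence of simple spaces, hence an equivalence. ∎

## 7. Mapping class groups

We apply $\flat$ to the whole argument. If $M$ is connected and $R\ne\emptyset$, then $\mathfrak n$ is all of $\pi_2$, so $B\mathrm{Diff}_R(M)^\flat=B\Gamma_R(M)$.

### 7.1 Formal changes

A map from $BH$ to a 2-type extends over $BH^\flat$ exactly when it kills $\mathfrak n$, and the space of extensions is then contractible. Thus $\flat$ applies coherently to any diagram whose maps preserve $\mathfrak n$.

We have $\pi_1\mathrm{Fr}(M)\cong\pi_1M\times\mathbb Z/2$, and the inclusion of a piece cut out by spheres is injective on this group. Membership in $\mathfrak n$ can therefore be tested on the pieces. It follows that all the maps of moduli spaces used above preserve $\mathfrak n$. For $\mathcal L$, the underlying manifold is the union of the necks. Also, $\flat$ preserves products, disjoint unions and free $E_\infty$-monoids.

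The long exact sequence of homotopy groups gives the following rule.

> (†) Let $F\to E\to B$ be a fibre sequence in which $\mathfrak n_E$ is the preimage of $\mathfrak n_B$. The fibre of $E^\flat\to B^\flat$ is a 1-type with the same components as $F$ and with fundamental groups $\pi_1F/\partial\mathfrak n_B$.

The fibres used in the proof change as follows.

* The discrete fibres for leaves and latitudes in §4 are unchanged. In Proposition 4.2, the colimit over $BO(3)$ becomes a colimit over $BO(3)^\flat$, and $BSO(4)$ becomes $BSO(4)^\flat$.
* Configuration spaces of framed points, or of pairs, become their 1-types, since $\partial\mathfrak n$ is trivial there. Diagonals have codimension three, so these 1-types are products. In Proposition 3.1, $\mathrm{Conf}_n(Z)$ becomes $(\tau_{\le1}Z)^n$. Lemma 2.2 applies to $\tau_{\le1}Z\times\mathbb R^\infty$, with disjointness meaning distinct second coordinates.
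* In the proof of (4), the fibre becomes $(B\pi_1\mathrm{Fr}M)^I$. The bound follows from the Künneth theorem alone.
* The fibre of $X^c_p\to\mathcal L_p$ becomes $\mathcal M(\mathbf{2t})^\flat$, as required in §§5–6.

The only remaining step is the case $\ell=0$ of Proposition 4.1. For a labelled system $\Sigma$ of disjoint essential spheres in $W$, let $\mathrm{Sub}(W,\Sigma)$ be the space of systems isotopic to it. Put
$$\Pi(W,\Sigma)=\pi_1\mathrm{Sub}(W,\Sigma)/\partial\mathfrak n .$$
By (†), the complex $K$ of essential spheres is replaced by a complex $K^\flat$ built from the spaces $B\Pi(W,\Sigma)$. We must show that $K^\flat$ is contractible when it is nonempty.

### 7.2 The complex of spheres

For disconnected $W$, the complex is a join, so assume $W$ is connected.

If $W=S^1\times S^2$, then Hatcher's computation of its diffeomorphism group [H81] shows that each $\mathrm{Sub}(W,\Sigma)$ with $\Sigma\neq\emptyset$ is a circle up to equivalence. Its fundamental group is detected in $\pi_1W$. Hence $K^\flat\simeq K$, and Lemma 2.3 applies. From now on assume $W\ne S^1\times S^2$.

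Call an essential sphere *nontrivial* if it is not parallel to a boundary sphere. Let $\widehat W$ be $W$ with its boundary spheres capped. We use two known facts, due to Laudenbach [L] and Hatcher [H95]; see [HW05, §§2–3] and [HW10, §4] for general $W$.

1. Disjoint isotopic essential spheres are parallel. Isotopic essential spheres that miss an essential system $\Sigma$, and are not parallel to a member of it, are isotopic in its complement.
2. Isotopy classes of systems of pairwise non-parallel nontrivial spheres form a finite-dimensional simplicial complex $\mathrm{Sph}(W)$. It is contractible if $\widehat W$ is reducible.

A parallel family is linearly ordered by a coorientation, and isotopies preserve this order. Indeed, no isotopy reverses the coorientation of an essential sphere. For a nonseparating sphere this follows from homology. For a separating sphere it follows from the fundamental groups and boundary components of the two sides.

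Let $K^0$ be obtained from $K$ by replacing each $\mathrm{Sub}(W,\Sigma)$ with a point. Adding the weights of parallel spheres maps $K^0$ to the simplicial complex of isotopy classes. Over each open simplex this map is a projection, with fibre a product of copies of the semisimplicial realisation of a point. These fibres are contractible, so the map is an equivalence. The same holds if we use only nontrivial spheres.

**Lemma 7.1.** *Every group $\Pi(W,\Sigma)$ is trivial.*

*Proof.* Fixing more of the boundary can only shrink $\partial\mathfrak n$, so we may fix all of $\partial W$.

*(a)* Suppose $\Sigma$ is one sphere bounding a ball with $a\ge1$ punctures. Fill these punctures to obtain $W'$. Over $B\mathrm{Diff}_\partial(W')$, forgetting $\Sigma$ is fibrewise the map from balls containing $a$ framed points to configurations of $a$ framed points. On fundamental groups this is the diagonal injection
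$$\pi_1W'\times(\mathbb Z/2)^a\longrightarrow(\pi_1W'\times\mathbb Z/2)^a.$$
After applying $\flat$, both fibres become their 1-types. So forgetting $\Sigma$ has discrete fibres, and $\Pi(W,\Sigma)=1$.

*(b)* Suppose $\Sigma'=\Sigma\cup S$, with $S$ in the piece $W_1$ of $W$ cut along $\Sigma$. The fibre of $\mathrm{Sub}(W,\Sigma')\to\mathrm{Sub}(W,\Sigma)$ is $\mathrm{Sub}(W_1,S)$, by fact 1 and the ordering of parallel spheres. Loops of diffeomorphisms of $W_1$ relative to its boundary extend by the identity. We obtain an exact sequence
$$\Pi(W_1,S)\to\Pi(W,\Sigma')\to\Pi(W,\Sigma)\to1.$$

*(c)* If $\widehat W$ is irreducible, every essential sphere in a piece bounds a punctured ball, so (a) and (b) prove the lemma. Otherwise we induct on $\dim\mathrm{Sph}(W)$.

By the surjectivity in (b), it suffices to treat systems containing a nontrivial sphere. Their pieces have sphere complexes of smaller dimension. By induction, the maps $\Pi(W,\Sigma')\to\Pi(W,\Sigma)$ between such systems are isomorphisms. Since $\mathrm{Sph}(W)$ is connected, all these groups are isomorphic to one group $\Pi$.

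If $W$ has at least two boundary spheres, a sphere enclosing exactly two of them is nontrivial. Then (a) gives $\Pi=1$.

If $W$ has at most one boundary sphere, a sphere is nontrivial exactly when it is essential in $\widehat W$. Form $K\to K^\flat\to K^0$ using only these spheres. Then $K$ is contractible by Lemma 2.3, and $K^0$ is contractible by fact 2. The fibres $B\Pi(W,\Sigma)$ form a locally constant diagram over $K^0$, so $K^\flat\simeq B\Pi$. But $K\to K^\flat$ is a colimit of 1-connected maps, so it is surjective on fundamental groups. Hence $\Pi=1$. ∎

Return to the complex of all essential spheres. By Lemma 7.1, $K^\flat\simeq K^0$, and this is equivalent to the simplicial complex of their isotopy classes. If $W$ has a boundary sphere, that complex is a cone whenever it is nonempty. Otherwise it is $\mathrm{Sph}(W)$, which is contractible when nonempty by fact 2.

Thus §§3–6 hold after applying $\flat$. This proves Theorems A, B and C for mapping class groups. ∎
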